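\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rem}[prop]{Remark}

\numberwithin{equation}{section}

\newcommand{\tb}{\mathtt{tb}}
\newcommand{\rot}{\mathtt{rot}}
\newcommand{\slk}{\mathtt{sl}}
\newcommand{\lk}{\mathtt{lk}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\xist}{\xi_{\mathrm{st}}}

\begin{document}

\title{The contact Berge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the knot types in the standard contact $3$-sphere
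that admit a Legendrian surgery to a lens space: they are
the unknot, the negative torus knots, and the negative Berge
knots of type~VII. This proves the contact Berge conjecture.
The resulting list of contact lens spaces is longer than the one
conjectured by Etnyre and Roy.
\end{abstract}

\maketitle

\section{Introduction}
The first non-trivial knots known to have a Dehn surgery to a lens
space were the torus knots~\cite{mose71}. J.~Berge~\cite{berg18} found
a general construction of such knots, and he sorted the examples into
twelve families. The Berge conjecture asserts that every integral
lens space surgery on a knot in $S^3$ arises from his construction.
J.~Greene~\cite{gree13} proved that Berge's knots account for all the
\emph{lens spaces} obtained in this way. The statement about
\emph{knots} is open; for knots of genus at most five it was recently
verified by M.~Schmalian and S.~Sivek~\cite{scsi26}.

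Both questions have contact versions. H.~Geiges and
S.~Onaran~\cite{geon18} asked which tight contact structures
on a lens space result from one Legendrian surgery on a contact
$3$-sphere. They realised all tight structures on $L(ns^2-s+1,s^2)$
using negative torus knots, in general in overtwisted spheres.
J.~Etnyre and A.~Roy~\cite{etro21} studied the standard sphere
$(S^3,\xist)$. Besides unknots and negative torus knots, they found
one family of Legendrian knots with a lens space surgery, yielding
$L(3n^2+3n+1,3n+1)$. They conjectured that no further contact lens
spaces occur \cite[Conjecture~1.10]{etro21}. They also formulated the
\emph{contact Berge conjecture} \cite[Remark~1.14]{etro21}: if Legendrian
surgery along a knot in $(S^3,\xist)$ gives a lens space, then the
knot is a Berge knot.

In this paper we prove the second conjecture and correct the first.
For coprime integers $2\leq a<b$, place the positive torus knot
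$T(a+b,b)$ on a Heegaard torus of~$S^3$. A curve of class $(1,1)$
crosses it $a$ times. Give the $a$ strands met by this curve one full
right-handed twist, and call the result~$K_{a,b}$; see
Section~\ref{section:VII} for details. These are the Berge knots of
type~VII that are not listed among the torus knots $T(b,b+1)$.
For instance, $K_{2,3}$ is the $(-2,3,7)$-pretzel knot.

\begin{thm}
\label{thm:main}
Legendrian surgery along a knot $L\subset(S^3,\xist)$ produces
a lens space if and only if one of the following holds, where $2\leq a<b$
are coprime:
\begin{itemize}
\item[(i)] $L$ is an unknot;
\item[(ii)] $L$ is a negative torus knot $T(a,-b)$ with $\tb(L)=-ab$;
\item[(iii)] $L$ is the mirror image of $K_{a,b}$, and
$\tb(L)=1-(a^2+ab+b^2)$.
\end{itemize}
Case \emph{(iii)} occurs for every pair $(a,b)$. In that case
$\rot(L)=\pm 1$, and the surgered contact structure is universally tight.
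\end{thm}

\begin{cor}
\label{cor:main}
Up to contactomorphism, the contact lens spaces obtained by Legendrian
surgery along a knot in $(S^3,\xist)$ are the following:
\begin{itemize}
\item[(i)] $L(p,1)$ with any tight contact structure;
\item[(ii)] $L(ab+1,a^2)$ with a contact structure coming from
a realisation of $T(a,-b)$ with maximal~$\tb$, as listed in~\cite{etho01};
\item[(iii)] $L(p,q)$, where $q^2+q+1\equiv 0\bmod p$, with its
universally tight contact structure.
\end{itemize}
\end{cor}

\begin{rem}
(1) The third family in \cite{etro21} corresponds to $b=a+1$. The pair
$(a,b)=(2,5)$ gives $L(39,16)$. This is not on the list
in~\cite{etro21}, since $39\neq 3n^2+3n+1$, and the only lens
spaces of order $39$ in (i) and (ii) are $L(39,1)$ and $L(39,4)$. So
Conjectures 1.10 and 1.13 of that paper are false as stated.

(2) The knots in (i) and (ii) of the theorem are classified up to
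Legendrian isotopy in \cite{elfr09,etho01}. In (iii) we determine the knot
type and the classical invariants, but not the number of Legendrian
isotopy classes. We make no claim about the topological Berge conjecture.

(3) The idea of attacking the Berge conjecture through the two Legendrian
knots of a grid diagram goes back to Baker--Grigsby~\cite{bagr09}, see
also~\cite{tovs18}. They work in the lens space, whereas
our main use of grid diagrams is in~$S^3$. Our treatment of
symplectic curves owes much to Boileau--Orevkov~\cite{boor01},
Golla--Starkston~\cite{gost22} and Etnyre--Golla~\cite{etgo22}. The
auxiliary unknot in Section~\ref{section:VII} is a seiferter in the
sense of~\cite{dmm12}.
\end{rem}

Here is the plan of the proof. Comparing the classification of Stein
fillings with Greene's changemaker condition leaves two possible
lattices (Section~\ref{section:fillings}). Accordingly, the mirror image
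$K$ of $L$ bounds a symplectic disc with either one cusp, or one cusp and
one ordinary multiple point (Section~\ref{section:discs}). In the first
case $K$ is a torus knot (Section~\ref{section:torus}). In the second,
the Legendrian knot provides a special braid representing~$K$. This braid
gives control over the tangent line at the cusp, and projecting along that
line shows that $K$ differs from a torus knot by a single twist
(Section~\ref{section:line}). In Section~\ref{section:VII} we identify
the twist, and in Section~\ref{section:existence} we construct the
Legendrian knots in~(iii).

For background on contact topology we refer to~\cite{geig08}.
The lens space $L(p,q)$, $p\geq 2$, is the $(-p/q)$-surgery on the unknot,
and $[c_1,\ldots,c_k]$ denotes a negative continued fraction.
Floer homology has coefficients in~$\Z_2$.

\section{Stein fillings of lens spaces}
\label{section:fillings}
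Let $L\subset(S^3,\xist)$ be a non-trivial Legendrian knot of genus~$g$
with a Legendrian surgery to a lens space. A positive lens space
surgery coefficient is at least $2g-1$ by~\cite{kmos07}, while
$\tb(L)-1\leq 2g-2$. So $\tb(L)-1=-p$ is negative.
Write $K$ for the mirror image of $L$, and $Y=S^3_p(K)$. The Legendrian
surgery gives a contact structure $\xi$ on $-Y$, filled by the Stein
trace~$X$. The knot $K$ is fibred~\cite{ni07}, and its open
book supports~$\xist$ by~\cite{hedd10}.

The meridian of $K$ is isotopic in $Y$ to the dual knot~$K^*$. Its class
$\mu$ generates $H_1(Y)=\Z_p$ and has self-linking $-1/p$.
By a \emph{core} of $Y$ we mean the core of a Heegaard solid torus; the
Heegaard torus is unique up to isotopy~\cite{bona83}. The two cores
have linking number $\pm1/p$. So if one of them represents
$\kappa\mu$, the other represents $\pm\kappa^{-1}\mu$. An oriented lens
space of order $p$ is determined by the self-linking of a core, hence
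$p$ and $\pm\kappa$ determine the pair $(Y,\pm\mu)$.

\begin{thm}[Lisca \cite{lisc08}; Christian--Li \cite{chli23},
Etnyre--Roy \cite{etro21}]
\label{thm:lisca}
Let $p/(p-q)=[c_1,\ldots,c_k]$ with $c_j\geq 2$. A Stein filling
with $b_2=1$ of any contact structure on $L(p,q)$ is diffeomorphic to
a manifold of the following form. Take an admissible zero continued
fraction $[n_1,\ldots,n_k]=0$ and indices $j_1\leq j_2$ such that
$c_j-n_j$ is the number of $\nu\in\{1,2\}$ with $j_\nu=j$. Present
$\partial(S^1\times D^3)$ as surgery on a chain of unknots with
framings~$n_j$. Then attach $(-1)$-framed $2$-handles to $S^1\times D^3$
along meridians of the components $j_1$ and~$j_2$.
\end{thm}

Such a zero continued fraction corresponds to a triangulated polygon with
vertices $0,1,\ldots,k$, where $n_j$ is the number of triangles at~$j$.
Each $i\in\{1,\ldots,k-1\}$ is the middle vertex of exactly one triangle
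$(i^-,i,i^+)$. Define $w_j\in\Z^2$ by
\[ w_0=(0,1),\qquad w_k=(1,0),\qquad w_i=w_{i^-}+w_{i^+},\]
and let $d(j)$ be the first coordinate of~$w_j$. Put
\[ d_1=d(j_1),\qquad d_2=d(j_2),\qquad\delta=|\det(w_{j_1},w_{j_2})|.\]
The filling has fundamental group $\Z_{\gcd(d_1,d_2)}$, so for our trace
$X$ the numbers $d_1,d_2$ are coprime. Call $j$ an \emph{ear} if it lies in
only one triangle. Since $c_j\geq 2$, only $0,j_1,j_2$ can be ears.

Let $P$ be the linear plumbing with weights $-c_j$ and boundary~$Y$,
and let $v_j$ be the classes of its spheres.
Blow down the two meridians, and then the chain. This shows that
$P\cup X$ has a diagonal basis $e_1,\ldots,e_{k-1},f_1,f_2$ of classes of
square $-1$ such that
\[ v_j=e_j-\sum_{i:\;j\in\{i^-,i^+\}}e_i-\sum_{\nu:\;j_\nu=j}f_\nu,
\qquad e_k:=0.\]
Let $\sigma$ be a generator of $H_2(X)$, written in this basis. It
generates the orthogonal complement of the~$v_j$, and $\sum\sigma_i^2=p$.

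\begin{thm}[Greene {\cite[Section~3]{gree15}}]
\label{thm:greene}
The vector $\sigma$ is a changemaker: every integer between $0$ and
$\sum|\sigma_i|$ is a sum of some of the~$|\sigma_i|$. Moreover,
$2g=p-\sum|\sigma_i|$.
\end{thm}

A cusp of type $(u,v)$ is the singularity $x^u=y^v$, with $u,v\geq 2$
coprime. Its normal crossing resolution has exceptional classes
$E_1,\ldots,E_r$ and multiplicities $m_1\geq\ldots\geq m_r=1$, where
$m_1=\min(u,v)$, $\sum m_i=u+v-1$ and $\sum m_i^2=uv$. The exceptional
divisor is a linear chain. Its components have classes $E_r$ and
$E_i-E_{i+1}-\cdots-E_{i'}$ for $i<r$.

\begin{prop}
\label{prop:lattice}
After renaming the basis vectors $E_1,\ldots,E_{r+1}$ and changing the signs
of some of them and of some~$v_j$, one of the following holds for coprime
integers $2\leq a<b$.
\begin{itemize}
\item[(A)] We have $p=ab+1$ and $\sigma=(m_1,\ldots,m_r,1)$, with the
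multiplicities of a cusp of type $(a,b)$. The $v_j$ are the components of its
exceptional divisor, with $E_r$ replaced by $E_r-E_{r+1}$.
\item[(B)] We have $\sigma=(m_1,\ldots,m_r,a)$, with the multiplicities of
a cusp of type $(b,a+b)$. With one exception, the $v_j$ are the components of
its exceptional divisor other than~$E_r$. Moreover,
\begin{equation}
\label{eqn:VII}
p=a^2+ab+b^2,\;\text{ and some core of $Y$ represents }\pm(b/a)\,\mu.
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
For $i^-<j<i^+$ write $w_j=\alpha w_{i^-}+\beta w_{i^+}$ and set
$h_i(j)=\min(\alpha,\beta)$. For all other $j$ set $h_i(j)=0$. Then
\[ \sum_j h_i(j)v_j=e_i-h_i(j_1)f_1-h_i(j_2)f_2,\qquad
\sum_j d(j)v_j=-d_1f_1-d_2f_2.\]
Hence
\[ \sigma=d_2f_1-d_1f_2+\sum_i\sigma_ie_i,\qquad
\sigma_i=d_2h_i(j_1)-d_1h_i(j_2).\]

We claim that one of $d_1,d_2,\delta$ equals~$1$. If $\delta=0$, then
$j_1=j_2$ and $d_1=d_2=1$. So suppose that all three are at least~$2$.
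If $h_i(j_1)$ or $h_i(j_2)$ vanishes, then $\sigma_i$ is a multiple of $d_1$
or~$d_2$. If neither vanishes, and $j_1,j_2\leq i$ or $j_1,j_2\geq i$,
then $h_i$ is given by the same linear form on $w_{j_1}$ and $w_{j_2}$.
Since $d_2w_{j_1}-d_1w_{j_2}=\pm\delta w_0$, in that case $\sigma_i$ is a
multiple of~$\delta$. There remains at most one index~$i$, with
$i^-<j_1<i<j_2<i^+$. If $i^-=0$, then $h_i(j_1)=d_1$, and $d_1$
divides~$\sigma_i$. A changemaker has an entry $\pm1$, so this
index must exist and satisfy $i^-\neq 0$. Expressing $w_{j_1},w_{j_2}$ in
terms of $w_{i^\pm}$, we then see that $d_1,d_2,\delta\geq 3$. So all other
non-zero entries of $\sigma$ have absolute value at least~$3$, and $2$ is
not a subset sum. This contradiction proves the claim.

If $d_1=d_2=1$, all entries of $\sigma$ are $0$ or $\pm1$, so $g=0$,
which we have excluded.

Suppose that exactly one $d_\nu$ equals~$1$. The neighbours of the vertex $0$
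are the $j$ with $d(j)=1$. They cut the boundary from $1$ to $k$ into intervals,
and each interval with interior vertices contains an ear with $d\geq 2$.
So there is exactly one such interval. If the first interval has no interior
vertices, then $1$ is an ear, and likewise for the last interval and~$k$.
After possibly reversing the chain, we therefore have $j_2=k$, and $j_1$
lies in the first interval. Then $i^-<j_1<i^+$ for all~$i$. Thus the $w_j$
are the rays of the toric blow-ups of the cone spanned by
$w_0$ and $w_k-w_0$ that are needed to reach~$w_{j_1}$. Replacing
$f_2$ by $-f_2$ gives (A), with $E_1=-f_2$ and $E_{r+1}=f_1$.

Finally, let $\delta=1$ and $\{d_1,d_2\}=\{a,b\}$ with $2\leq a<b$.
Then $j_1,j_2$ span an edge of the triangulation. No ear lies
between them, so $j_2=j_1+1$. Take this edge as the base of the polygon;
the triangles form a strip leading from it to the only other possible ear,
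the vertex~$0$. Replace $w_j$ and $v_j$ by their negatives for $j\leq j_1$.
With respect to the new base, the vector at the apex of each triangle
is again the sum of the other two. The coefficients of $e_i$ in the $v_j$ are
those of this linear relation, up to a common sign. So we can
choose the signs of the basis vectors such that the $v_j$ with $j\neq j_1,j_2$
are the components, other than the last, of the toric blow-ups leading to
\[ w_0=d_2w_{j_1}+d_1w_{j_2},\]
and $v_{j_\nu}$ is $f_\nu$ minus the classes of the triangles at~$j_\nu$.
Say $d_1=a$; the other case is symmetric. Omit $v_{j_2}$, and regard $v_{j_1}$
as the first exceptional curve over the cone spanned by
$w_{j_2}$ and $w_{j_1}-w_{j_2}$. In this basis $w_0=(a+b,b)$. This gives
the lattice in~(B), with $E_1=f_1$ and $E_{r+1}=f_2$, and
$p=b(a+b)+a^2$.

Restricting the class $f_1$ to $P$ and to $X$ shows that the meridian of the
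sphere $v_{j_1}$ represents $\pm d_2\mu$. As $c_j=n_j$ for $j<j_1$, this
meridian is homologous to $\pm d_1$ times the meridian of~$v_1$, which is
a core. This proves~\eqref{eqn:VII}.
\end{proof}

\begin{ex}
For $-Y=L(19,7)$ we have $19/12=[2,3,2,3]$. The zero continued fraction
$[2,2,1,3]$ gives $(d_1,d_2,\delta)=(2,3,1)$ and $\sigma=(3,2,1,1,2)$.
Up to signs, the spheres of $P$ are
\[ E_3-E_4,\quad E_1-E_2-E_3,\quad E_5-E_2,\quad E_2-E_3-E_4.\]
Omitting the third one and adding $E_4$ gives the resolution of a cusp
of type $(3,5)$.
\end{ex}

\begin{lem}
\label{lem:ut}
If \eqref{eqn:VII} holds, then $\xi$ is universally tight and
$\rot(L)\equiv\pm1\bmod p$.
\end{lem}

\begin{proof}
The residue $\pm(\kappa+\kappa^{-1})$ does not depend on the choice
of core, and by \eqref{eqn:VII} it equals~$\pm1$.

Suppose $\xi$ is virtually overtwisted, and present it by Legendrian
surgery on a chain of unknots. By \cite[Theorem~1.22]{etro21}, a filling is
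obtained by deleting some components so that consistently stabilised
subchains remain, filling the corresponding lens spaces, and attaching
the deleted $2$-handles to the boundary connected sum of these fillings. At
least one component must be deleted, and each contributes $1$ to~$b_2$.
So for $X$ exactly one component is deleted, with framing $-c$ say, and
the two subchains are filled by rational homology balls. By
\cite[Lemma~1.6]{etro21}, read from the deleted component they represent
fractions $t_i^2/(t_iu_i-1)$ with $0<u_i<t_i$; for an empty subchain
put $t_i=u_i=1$. The balls have fundamental groups $\Z_{t_i}$, generated by
the cores along which the handle runs. So $t_1,t_2$ are coprime,
and a generator of $H_2(X)$ runs $t_1t_2$ times over the handle.
Evaluating the continued fraction gives
\[ p=t_1^2+t_2^2+\delta' t_1t_2,\qquad
\delta'=(c-2)t_1t_2+(t_1-u_1)t_2+(t_2-u_2)t_1.\]
The belt circle of the handle represents $\pm t_1t_2\mu$, and also $\pm t_1^2$
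times a core. Thus $\kappa=\pm t_2/t_1$, and $\delta'\equiv\pm1\bmod p$.
However, since the whole chain is not consistently stabilised, we have
$c\geq 3$ if one subchain is empty, and $c\geq 4$ if both are. In all
cases $2\leq\delta'\leq p-2$, a contradiction.

The Euler class of a universally tight structure on $-Y$ is dual to the
sum of the two cores, oriented so that they have linking number $1/p$. In
$-Y$ the class $\mu$ has self-linking $1/p$, so this sum is
\begin{equation}
\label{eqn:euler}
\pm(\kappa+\kappa^{-1})\mu=\pm\mu.
\end{equation}
On the other hand, the Euler class of $\xi$ is dual to $\pm\rot(L)\mu$.
\end{proof}

\section{Singular symplectic discs}
\label{section:discs}
A \emph{singular symplectic curve} is a symplectic surface with finitely
many singular points, each modelled on a complex curve in a Darboux
chart~\cite[Definition~2.5]{gost22}. Such a curve in $\C^2$ will be called
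\emph{conical} if, outside a compact set, it is the cone over a transverse
link in $(S^3,\xist)$, its \emph{link}. We regard $K$ as a transverse knot,
namely the binding of its open book; its self-linking number is $2g-1$.

\begin{prop}
\label{prop:disc}
The transverse knot $K$ is the link of a conical curve $\Sigma\subset\C^2$
whose normalisation is a plane. In case \emph{(A)}, its only singularity
is a cusp of type $(a,b)$. In case \emph{(B)}, its singularities are a cusp
of type $(b,a+b)$ and an ordinary $a$-fold point.
\end{prop}

\begin{proof}
\emph{Step 1: a cobordism.} We use a toric version of the handles
of D.~Gay~\cite{gay02}. Let $\theta$ be the fibration of the exterior of $K$,
and let $\alpha$ be a contact form with $\rmd\alpha$ positive on the pages.
Near the boundary we take $\alpha=G\,\rmd\theta+F\,\rmd\varphi$,
where $\partial_\theta$ is the meridian, $\partial_\varphi$ the longitude,
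and $F,G>0$ depend only on the collar coordinate. Prolong the collar, with $F$
increasing and $(G,F)$ turning counterclockwise, until $pG+F=0$.
Collapsing the curves of slope $p$ on the last torus gives a contact structure
$\xi_K$ on~$Y$, supported by the rational open book with binding~$K^*$.
Since $p\geq 2g$ by Theorem~\ref{thm:greene}, this contact
structure is tight \cite[Theorem~1.2]{hepl13}.

In $\bigl([0,\infty)\times Y,\rmd(\rme^t\alpha)\bigr)$, the torus action on
the collar has moment map $\rme^t(G,F)$. Choose $c>\max(-G)$, and perform the
symplectic cut that retains $\{\rme^tG\geq -c\}$. This collapses the
meridians over a half-line starting at the smooth corner $(-c,pc)$. The
result is the $2$-handle cobordism $W$ from $Y$ to~$S^3$, with a
half-infinite collar at the top. Its cocore $\Sigma_0$ is the symplectic
plane over the half-line. For large $t$, the primitive
$\rme^t\alpha+c\,\rmd\theta$ is smooth along~$\Sigma_0$. Its Liouville field is
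transverse to the levels of $t$ and tangent to~$\Sigma_0$, and on such a level it
induces a contact form adapted to the open book of~$K$. Truncating there, we
obtain a strong symplectic cobordism $W$ from $(Y,\xi_K)$ to $(S^3,\xist)$,
containing a symplectic disc $\Sigma_0$ with boundary~$K$.

\emph{Step 2: symplectic spheres.}
By the classification of Giroux and Honda \cite{giro00,hond00}, the
plumbing $P$ has a Stein structure filling~$\xi_K$, given by a Legendrian chain.
Then $Q=P\cup W$ is a strong filling of $(S^3,\xist)$, hence a blow-up of the
ball~\cite{grom85,mcdu90}. Smoothly, $Q$ is $P\cup X$ with a ball removed, and
$\Sigma_0$ is dual to~$\pm\sigma$. The exceptional classes form a diagonal
basis. They intersect $\Sigma_0$ non-negatively, because they have nodal
holomorphic representatives for an almost complex structure that makes
$\Sigma_0$ holomorphic and $\partial Q$ convex. All entries of $\sigma$ in
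Proposition~\ref{prop:lattice} are positive. So, after an overall change of
sign if necessary, the exceptional classes are the~$E_i$, and
$\Sigma_0\cdot E_i=\sigma_i$. In particular, $c_1(E_i)=1$.

Consider the whole chain in case (A), and the two subchains left after omitting
the exceptional sphere in case~(B). Their spheres have classes of the form
$E_i-\sum E_j$, so $c_1(v)=2+v\cdot v$, and consecutive ones intersect
positively. Hence the corresponding disjoint Stein subdomains of $P$
induce on their boundaries the same spin$^c$ structures as the minimal
resolutions of the cyclic quotient singularities. Tight contact structures on a
lens space are determined up to isotopy by their spin$^c$ structures
\cite{giro00,hond00}. So we can replace these subdomains by small copies of the
resolutions, without changing the smooth pair $(Q,\Sigma_0)$. Now the
spheres in question are symplectic and disjoint from~$\Sigma_0$. The
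previous paragraph still applies to the new symplectic form.

\emph{Step 3: blowing down.}
Choose a tame $J$ that makes these spheres and $\Sigma_0$ holomorphic, and
$\partial Q$ convex. An irreducible closed $J$-curve of class
$\sum x_iE_i$ satisfies $\sum x_i(x_i+1)\leq 2$ by the adjunction inequality.
As it has positive area, it is an embedded sphere in a class
$E_i-\sum_{j\in I}E_j$. So a nodal representative of $E_i$ has a component
of this form, and it is irreducible if $I$ is empty.

Let $E$ be the class $E_{r+1}$ in case (A), and $E_r$ in case~(B). Every
earlier class $E_j$ has larger area than~$E$, since $E_j-E$ is a non-zero sum of
copies of $E$ and of our symplectic spheres. In case (B) we also have
$\Sigma_0\cdot(E-E_{r+1})<0$. Thus $I$ is empty for~$E$.

Next consider $E_{r+1}$ in case (B), and suppose that $I$ has a least
element~$j$. If $j>1$, the component has negative intersection with the sphere
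$E_{j-1}-E_j-\cdots$. If $j=1$, it has intersection at most $a-b<0$
with~$\Sigma_0$. Both are impossible.

So $E$ is represented by an embedded sphere, which completes our spheres to the
exceptional divisor of the cusp. It meets $\Sigma_0$ once, away from the other
components. In case (B) there is a further exceptional sphere, disjoint from this
divisor. After a perturbation it meets $\Sigma_0$ in $a$ positive transverse points.
Blowing down everything, as in \cite[Section~3]{gost22}, gives a singular
symplectic disc as required in a minimal filling of $(S^3,\xist)$.
The completion of this filling is the standard $\C^2$ by~\cite{grom85,mcdu90}.
\end{proof}

\section{The lens spaces $L(ab+1,a^2)$}
\label{section:torus}
We use coordinates $(z,w)$ on~$\C^2$. A braid $\beta$ is closed up
in a thin neighbourhood of the circle $\{w=0\}\subset S^3$, which gives a
transverse link $\hat\beta$ with axis $\{z=0\}$. A \emph{braided surface} is a
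surface in $D^2\times\C$ that projects to $D^2$ as a branched covering, and
that is modelled on complex curve germs at the finitely many points where it is
singular or tangent to a fibre. Its boundary braid is a product of conjugates of
the local monodromies. Conversely, any such factorisation is realised by a
braided surface which is complex near these points, see~\cite{khku03}. The
next lemma is the pencil argument of~\cite{boor01}.

\begin{lem}
\label{lem:pencil}
Let $\Sigma$ be a conical curve whose link is transversely isotopic
to~$\hat\beta$. Then $\beta$ bounds a braided surface with the same
singularities and the same normalisation as a large compact part of~$\Sigma$.

Suppose in addition that $\ell$ is a smooth plane such that $\Sigma\cup\ell$ is
a conical curve, with link transversely isotopic to the union of $\hat\beta$
and its axis. Then $\ell$ may be taken to be a fibre of the projection.
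\end{lem}

\begin{proof}
A transverse isotopy extends to a contact isotopy of~$S^3$. Lift this to a
Hamiltonian isotopy of $\C^2\setminus\{0\}$, and cut off the Hamiltonian on a ball
containing the non-conical part. Thus we may assume that the link is $\hat\beta$,
and that $\ell$ equals $\{z=0\}$ near infinity.

Compactify a large ball to $\CP^2$, and let $o$ be the common point of the
vertical lines $\{z=\text{const}\}$. For large $R$, choose a tame $J$, integrable
near the singular points, such that $\Sigma\cap\{|z|\leq R\}$, the closure of
$\ell$, and all vertical lines with $|z|\geq R$ are holomorphic. This is
possible because the cone over $\hat\beta$ is $C^1$-close to $\{w=0\}$.
The $J$-lines through $o$ form a pencil~\cite{grom85}, which contains these
vertical lines and~$\ell$. It fibres $\{|z|\leq R\}$ by planes over a disc.
By positivity of intersections, $\Sigma$ is braided with respect to
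this fibration, and the boundary braid is~$\beta$.
\end{proof}

After a small perturbation of the braided surface we may assume, when convenient,
that no tangent line at a singular point is a fibre, and that the remaining critical
points are simple branch points. The monodromy of such a branch point is a
positive half twist.

\begin{prop}
\label{prop:torus}
In case \emph{(A)}, $K$ is the torus knot $T(a,b)$, and $\tb(L)=-ab$.
\end{prop}

\begin{proof}
Write the transverse knot $K$ as a closed braid~$\beta$. By
Proposition~\ref{prop:disc} and Lemma~\ref{lem:pencil}, $\beta$ is the product
of the monodromy of the cusp and of positive half twists. The closure of the
first factor is the split union of $T(a,b)$ and an unlink, and each half twist
attaches a band. Since the braided surface is a disc, this
describes a ribbon concordance from $T(a,b)$ to~$K$.
By Theorem~\ref{thm:greene}, $2g=ab+1-(a+b)$, so the two knots have the same genus.
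A ribbon concordance from a knot to a fibred knot with Alexander polynomial
of the same degree forces the two to be equal \cite[Lemma~3.4]{gord81}.
Finally, $\tb(L)=1-p=-ab$.
\end{proof}

\section{The tangent line at the cusp}
\label{section:line}
Place the punctures of the braid group $B_n$ at the $n$-th roots of unity. Let
$\rho$ be the rotation by $2\pi/n$, so that $\rho^n=\Delta^2$ is the full twist.
Call a braid \emph{cyclically positive} if it is a product of positive
half twists along chords joining neighbouring punctures.

\begin{lem}
\label{lem:grid}
There are positive integers $x\geq y$ with
\[ x+y=p-2g,\qquad x-y=|\rot(L)|,\]
such that the transverse knot $K$ is the closure of a braid
$\rho^y\pi^{-1}\in B_x$ with $\pi$ cyclically positive.
\end{lem}

\begin{proof}
By a theorem of Dynnikov and Prasolov~\cite{dypr13}, any two Legendrian knots of
mutually mirror knot types are realised by a single grid diagram and its rotation
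through a right angle. Apply this to a Legendrian approximation of $K$ and to~$L$.

We follow the conventions of \cite[Section~2]{ngth09}; in particular, vertical
segments pass over horizontal ones. The grid diagram determines a braid $\beta$
running to the right, with one strand for each leftward segment. It also
determines a braid $\beta'$ running upwards, with one strand for each downward segment.
Let $x$ and $y$ be the numbers of strands. Both braids close up to the transverse
knot~$K$, so their exponent sums are $2g-1+x$ and $2g-1+y$. Reflection of the
diagram in a horizontal line turns them into the rightward and the downward braid
of the new diagram. By \cite[Section~2.5]{ngth09}, the self-linking numbers of
these mirrored braids are the two numbers $\tb(L)\pm\rot(L)$. Hence
\[ \{\tb(L)\pm\rot(L)\}=\{1-2g-2x,\;1-2g-2y\},\]
which gives $x+y=p-2g$ and $|x-y|=|\rot(L)|$. Reflection in the diagonal,
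with the markings interchanged, swaps $\beta$ and $\beta'$. So we may assume
$x\geq y$.

Now regard the vertical coordinate of the grid as the angle on a circle in the
braid disc, with `upwards' being counterclockwise and `over' meaning inside.
A vertical segment moves one puncture through the interior of the circle.
We may perform this move just inside the circle, always counterclockwise. Each
puncture passed on the way contributes a negative half twist of neighbours.
Altogether the punctures travel $y$ times around the circle. Since conjugation by
$\rho$ permutes the half twists of neighbours, $\beta$ has the stated form.
\end{proof}

For the rest of this section we are in case~(B), and we set $s=a+b$. Then
$p-2g=\sum\sigma_i=2s-1$. Lemma~\ref{lem:grid} gives $|\rot(L)|\leq p-2g-2$,
so $\rot(L)=\pm1$ by Lemma~\ref{lem:ut}. Thus $(x,y)=(s,s-1)$, and $K$ is the
closure of
\begin{equation}
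\label{eqn:beta}
\beta=\Delta^2\gamma^{-1}\in B_s,\qquad\gamma=\pi\rho,\quad
\pi\text{ cyclically positive}.
\end{equation}

If an isotopy of $\C$ moves the punctures along paths $\zeta_j(t)$, the
\emph{linking number} of a closed orbit $\zeta(t)$ is the winding number of
$\prod_j(\zeta(t)-\zeta_j(t))$.

\begin{lem}
\label{lem:fixed}
The braid $\gamma$ is traced by a Hamiltonian isotopy of $\C$, supported in
$\{|\zeta|\leq 3\}$, whose time-$1$ map has no fixed points with $2<|\zeta|<3$,
and whose fixed points in the invariant disc $\{|\zeta|\leq 2\}$ all have
positive linking number.
\end{lem}

\begin{proof}
Let $\vartheta\in[0,1)$ be the value of $\frac{1}{2\pi}\arg(\zeta^s-1)$. This
function jumps along the radial rays from the punctures to infinity.
For an isotopy $\psi_t$ permuting the punctures, define the index of a point
$\zeta$ other than a puncture as the total change of
$\frac{1}{2\pi}\arg\prod_j(\psi_t(\zeta)-\zeta_j(t))$, minus
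$\vartheta(\psi_1(\zeta))-\vartheta(\zeta)$. The index is an integer. It is additive
under concatenation, and for a fixed point it is the linking number.

Represent $\rho$ by the rigid rotation on $\{|\zeta|\leq 2\}$, with the angle
decreasing to zero over $2\leq|\zeta|\leq 3$. Every point with $|\zeta|\leq 2$ has
index~$1$.

For a half twist, take a disc neighbourhood of the chord inside $\{|\zeta|<2\}$
that meets only the two relevant rays, each in an arc. Identify it with a round
disc, preserving area, so that these arcs become opposite radial segments.
Rotate an inner disc containing the two punctures rigidly through~$\pi$,
and let the angle decrease to zero in the remaining collar. Points outside the disc
have index~$0$. The index of a point in the collar counts its crossings with the rays,
all of which are positive. On the inner disc the index is constant, since
the rotation interchanges the rays, so it equals~$1$.

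For the concatenation of these isotopies, every point with $|\zeta|\leq 2$
therefore has index at least~$1$. Points with $2<|\zeta|<3$ are rotated through an
angle in $(0,2\pi/s]$.
\end{proof}

\begin{prop}
\label{prop:twist}
In case \emph{(B)}, $\beta$ is conjugate to $\rho^b\tau_C$, where $\tau_C$ is the
right-handed Dehn twist along a curve $C$ enclosing $a$ punctures.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:disc} and Lemma~\ref{lem:pencil}, $\beta$ bounds a
braided disc $\Sigma$ over $\{|z|\leq 1\}$ with an ordinary $a$-fold point and a
cusp modelled on $w^b=z^s$. We look for a tangent line at the cusp that stays away
from $\Sigma$ everywhere else.

\emph{Step 1: a long neck.}
Consider $\CP^2\setminus\{o\}$ as a line bundle over the $z$-sphere. Over
$\{1\leq|z|\leq\infty\}$ we use the fibre coordinate $\zeta=w/z$, and we write
$z=\rme^{2\pi(r+\rmi t)}$. In the coordinate $\zeta$, the boundary braid of
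$\Sigma$ is~$\gamma^{-1}$. Let $X_t$ be a $1$-periodic Hamiltonian vector field
generating the time reversal of the isotopy in Lemma~\ref{lem:fixed}. We may assume that
$\Sigma$ continues over the neck $0\leq r\leq R$ as the cylinder over the
orbits of the punctures.

Modify the standard complex structure by a compactly supported $(0,1)$-form on the base
with values in the vertical vector fields. This gives an almost complex
structure $J_R$ for which the projection and the fibres are still holomorphic. We
choose the form as follows. Over $\{|z|\leq 1\}$ it is independent of~$R$,
vanishes near the critical points of~$\Sigma$, and makes $\Sigma$ holomorphic.
Over the neck, the holomorphic sections are the solutions of
\[ \partial_r\zeta+\rmi\bigl(\partial_t\zeta-X_t(\zeta)\bigr)=0.\]
Over $R\leq r\leq R+1$ we cut off $X_t$ by a fixed function of $r-R$.
Then $\Sigma$ is holomorphic, and so is the section $\{\zeta=4\}$ over $\{r\geq0\}$.

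Conjugating by $w\mapsto\varepsilon w$ makes $J_R$ arbitrarily $C^0$-close to the
standard structure, so $J_R$ is tame. By~\cite{grom85} there is a $J_R$-line
$\ell_R$ tangent to the cusp. It is not one of the vertical lines, so it avoids $o$
and is a section. Near the cusp it has the form $w=O(z^2)$. Since $s<2b$,
its local intersection number with $\Sigma$ at that point is~$s$.

\emph{Step 2: the line in the neck.}
Compactify the fibres to spheres, with an area form that is standard on
$\{|\zeta|\leq 3\}$. Over the neck, let $\Omega$ be the closed $2$-form that restricts
to this area form and has $\partial_r$ and $\partial_t+X_t$ in its kernel. On
$\ell_R$ it equals $|\partial_t\zeta-X_t(\zeta)|^2\,\rmd r\wedge\rmd t$.
Extend $\Omega$ over the two remaining discs of the base, independently of~$R$,
as a closed form positive on the fibres. Over each disc, adding the pull-back
of a large area form makes it tame~$J_R$. So the integrals of $\Omega$ over these
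two parts of $\ell_R$ are bounded below, uniformly in~$R$. The total integral is a
homological constant. Hence the integral over the neck is bounded, and there
is a level $r_R\in[0,R]$ on which the loop $\zeta_R(t)$ cut out by $\ell_R$
satisfies
\[ \int_0^1|\dot\zeta_R-X_t(\zeta_R)|^2\,\rmd t=O(1/R).\]
A subsequence of these loops converges uniformly to a $1$-periodic orbit of $X_t$
on the sphere. This orbit avoids the punctures, which have period $s>1$.

Let $\lambda_R$ be the linking number of $\zeta_R$ with the braid~$\gamma^{-1}$.
Over the disc bounded by the level~$r_R$, the curves $\ell_R$ and $\Sigma$ have
intersection number $s+\lambda_R$. By positivity of intersections and Step~1,
$\lambda_R\geq 0$. Closed orbits in $\{|\zeta|\leq 2\}$ have negative linking number,
so the limit is a constant orbit with $3\leq|\zeta|\leq\infty$. For large $R$ in
the subsequence, $\zeta_R$ therefore lies in $\{|\zeta|>2\}$, and $\lambda_R=sN$,
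where $N$ is its winding number about the origin. If the limit is finite, then $N=0$.
If it is $\infty$, then $\ell_R$ has intersection number $-N$ with
$\{\zeta=4\}$ over the disc $\{r\geq r_R\}$. So $N\leq 0$, and again $N=0$.

Fix such an~$R$, and restrict to the disc bounded by the level~$r_R$. There
$\ell=\ell_R$ meets $\Sigma$ only at the cusp. The boundary of $\Sigma\cup\ell$ is
isotopic, as a braid, to the union of $\beta$ and the encircling strand $w=4z$.

\emph{Step 3: a new pencil.}
Extend $\Sigma\cup\ell$ by the cone over its boundary, smooth the corner, and
shrink in the $w$-direction. The result is a conical curve, for it is complex
near the critical points and $C^1$-close to horizontal elsewhere. The link
of $\ell$ is transversely isotopic, in the complement of~$\hat\beta$, to a Hopf circle
$\{w=cz\}$ with $|c|$ larger than the slopes $|w/z|$ on~$\hat\beta$.
Letting $c\to\infty$ moves it to the axis. By Lemma~\ref{lem:pencil}, $\beta$ bounds
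a braided disc in which the tangent line of the cusp is a fibre.

At this fibre all $s$ sheets come together, with local model $w^s=z^b$ and
monodromy~$\rho^b$. An $s$-sheeted covering of a disc by a disc has total ramification
$s-1$, so there is no further ramification. The only other critical
fibre contains the $a$-fold point, whose branches are transverse to that fibre.
Its monodromy is a Dehn twist~$\tau_C$.
\end{proof}

\section{The lens spaces $L(a^2+ab+b^2,q)$}
\label{section:VII}
Fix coprime integers $2\leq a<b$, and put
\[ s=a+b,\qquad T=T(s,b),\qquad n=sb,\qquad p=n+a^2.\]
The surgered manifold $Y_0=S^3_n(T)$ is a connected sum of lens spaces of orders
$s$ and~$b$. A \emph{twisting circle} is an unknot $C$ bounding a disc that meets
$T$ in $a$ points, all of the same sign. Surgery on $C$ with coefficient $-1$
turns $T$ into a knot~$K_C$. Proposition~\ref{prop:twist} says that in case (B)
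our knot $K$ is of this form.

Write $M_C$ for the exterior of $C$ in~$Y_0$, with slopes measured in~$S^3$.
Then $M_C(\infty)=Y_0$ and $M_C(-1)=S^3_p(K_C)$. As $a$ is prime to~$n$, we have
$H_1(M_C)=\Z$. The slope $a^2/n$ bounds a Seifert surface in~$M_C$. The core
of the $(-1)$-filling represents $\pm a\mu$. We call $C$ \emph{standard} if
it is the connected sum of cores of the two summands of~$Y_0$. In that case
$M_C$ is the union of two solid tori $V_1,V_2$ along an annulus $A$ with boundary
slope~$\infty$, which winds $s$ times around $V_1$ and $b$ times around~$V_2$.

\begin{ex}
\label{ex:model}
On the Heegaard torus containing $T$, take a $(1,1)$-curve that meets $T$ in
$a$ points, and remove a short arc disjoint from~$T$. Thicken the remaining arc
in the normal direction to a disc, and let $C_0$ be its boundary. By definition,
$K_{a,b}=K_{C_0}$. The circle $C_0$ is the band sum of the two
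push-offs of the $(1,1)$-curve, which are cores of the two solid tori. The band
crosses the cabling annulus of $T$ once. In $Y_0$ this annulus extends to the
reducing sphere, so $C_0$ is standard.
\end{ex}

\begin{prop}
\label{prop:simple}
If $C$ is standard, then $S^3_p(K_C)$ is a lens space satisfying~\eqref{eqn:VII},
the dual knot is simple (that is, of grid number one), and $K_C=K_{a,b}$.
\end{prop}

\begin{proof}
The manifold $M=M_C$ is Seifert fibred with two singular fibres and fibre
slope~$\infty$. So every integral filling is a lens space. In $M(-1)$ the annulus
$A$ extends to a Heegaard torus. The core of the filling is a regular fibre, so
$\pm a\mu$ is $s$ times the class of a core. Since $a/s\equiv-b/a\bmod p$,
this gives~\eqref{eqn:VII}.

Let $K^*\subset M$ be the knot dual to~$T$. Isotope $A$ so that it meets $K^*$ in
the least possible number $m$ of points; $m$ is even. The twisting disc
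gives a planar surface $D$ in the exterior of $K^*$ in~$M$. Its $a$ inner boundary
circles each meet a meridian of $K^*$ once, and its outer boundary meets each component
of $\partial A$ once. If $m=0$, then in the exterior of $K^*$ the core of $A$ is
homologous to a multiple of the core of one of the~$V_i$, by a factor $s$ or~$b$.
This is impossible, as it has intersection number $\pm1$ with~$D$.

We use the intersection graph of $A$ and $D$ as in \cite[Section~2.5]{cgls87}. It lies
in a disc and has $a$ parallel vertices, each carrying the labels $1,\ldots,m$
once. Exactly two ends of edges lie on the boundary of the disc. Since $A$ is
incompressible and $m$ is minimal, we may assume that no circle of intersection
bounds a disc in~$D$.

There is no Scharlemann cycle. One of length $1$ would allow us to reduce~$m$.
One of length $l\geq 2$, together with the sphere in $Y_0$ obtained by capping
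off~$A$, would produce a lens space summand of $Y_0$ of order~$l$. But the corners
of a Scharlemann cycle lie at distinct vertices, so $l\leq a<b<s$.

Suppose that no edge leads from a label $x$ to the boundary of the disc. By the
parity rule, no edge has the label $x$ at both ends. Leaving each
vertex at the label~$x$, we therefore find an $x$-cycle. All vertices are
parallel, so it is a great $x$-cycle, and it encloses a Scharlemann cycle
\cite[Lemma~2.6.2]{cgls87}. Hence every label occurs on one of the at most two edges
leading to the boundary, and $m=2$. Any cycle in the graph would now be an $x$-cycle.
So the graph is a single path through all the vertices. It cuts $D$ into two discs
$D_i\subset H_i$, where $H_i$ is the exterior in $V_i$ of the arc
$k_i=K^*\cap V_i$. The meridian of $k_i$ crosses $\partial D_i$ exactly $a$ times,
always in the same direction.

Cutting $H_i$ along $D_i$ gives an irreducible manifold $H_i'$ bounded by a torus. The
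group $\pi_1(V_i)=\Z$ is the quotient of $\pi_1(H_i')*\langle t\rangle$ by one relator,
in which $t$ occurs only with positive exponents. By Levin's theorem~\cite{levi62},
$\pi_1(H_i')$ injects into such a quotient. So $H_i'$ is a solid torus, and $H_i$ is a
handlebody of genus two. A $2$-handle attached along the meridian of $k_i$ gives a solid
torus. Hence this meridian is primitive~\cite{gord87}, and $k_i$ is a trivial arc.

Thus $K^*$ is a $1$-bridge knot in $M(-1)$. Having an integral surgery to~$S^3$, it is
simple \cite[Theorem~2]{berg18}, see also \cite{hedd11,rasm07}. A simple knot is
determined by its homology class. By \eqref{eqn:VII}, the pairs
$(S^3_p(K_C),\pm\mu)$ are the same for all standard~$C$. So the exteriors of
$K_C$ and $K_{a,b}$ are orientation-preservingly diffeomorphic, and the knots
agree by~\cite{golu89}.
\end{proof}

The residue $\kappa=b/a$ satisfies $\kappa^2+\kappa+1\equiv 0\bmod p$. This is the
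congruence that defines Berge's type~VII, see \cite[Section~1.2]{gree13}.

\begin{prop}
\label{prop:standard}
If $S^3_p(K_C)$ is a lens space satisfying \eqref{eqn:VII}, then $C$ is standard.
\end{prop}

\begin{proof}
Write $M=M_C$ and $Y=M(-1)$. We first show that $M(0)$ is an L-space, by
comparison with~$C_0$. Consider the exact triangle
\[ \HF(Y_0)\stackrel{F}{\longrightarrow}\HF(Y)\longrightarrow\HF(M(0))
\longrightarrow\HF(Y_0).\]
The map $F$ is induced by a negative definite $2$-handle cobordism between
L-spaces. On $HF^\infty$ each spin$^c$ structure $\mathfrak{t}$ on this cobordism
induces an isomorphism \cite[Section~9]{ozsz03}. So its contribution to $F$ is
non-zero precisely when
\begin{equation}
\label{eqn:degree}
d(Y,\mathfrak{t}|_Y)-d(Y_0,\mathfrak{t}|_{Y_0})=
\tfrac14\bigl(c_1(\mathfrak{t})^2+1\bigr).
\end{equation}
The spin$^c$ structures, their restrictions, and the squares of their Chern classes are
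described by the linking matrix of $T\cup C$, which is the same as that of $T\cup C_0$.
Since $p$ is odd, a spin$^c$ structure on $Y$ is determined by its Chern class, a
multiple of~$\mu$. By \eqref{eqn:VII}, the pair $(Y,\pm\mu)$ is also the same as
for~$C_0$, and $d$ is invariant under conjugation. So $F$ has the same matrix for
$C$ and for~$C_0$. As $M_{C_0}(0)$ is a lens space of order~$a^2$, it follows that
$\HF(M(0))$ has rank $a^2=|H_1(M(0))|$.

By J.~and S.~Rasmussen~\cite{rara17}, the L-space slopes of $M$ form an interval, and
the core of the filling along an interior slope is Floer simple. The interval contains
$\infty,-1,0$, but not $a^2/n$. So the core of the $(-1)$-filling is Floer simple
in~$Y$. A Floer simple knot in an L-space minimises the rational genus in its homology
class \cite[Theorem~1.2]{niwu14}. The class $\pm a\mu$ also contains the knot
with exterior $M_{C_0}$, which is the exterior of $T(s,b)$ up to diffeomorphism. Hence a
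minimal Seifert surface $S$ in $M$ satisfies
\begin{equation}
\label{eqn:genus}
-\chi(S)\leq n-s-b.
\end{equation}

The manifold $M$ is irreducible, because it has a lens space filling and $H_1(M)=\Z$.
It is not a solid torus, because $Y_0$ is a connected sum. Matignon and
Sayari~\cite{masa03} prove that for a reducing slope of such a manifold, either some
essential sphere meets the core of the filling twice, or the distance of the slope from
$\partial S$ is at most $-\chi(S)$. Here that distance is~$n$. So by \eqref{eqn:genus}
we have $M=M_1\cup_A M_2$, where $A$ is an essential annulus of slope $\infty$, and
$M_1,M_2$ are exteriors of knots generating the first homology of the summands of
orders $s,b$.

We may assume that $S$ meets $A$ in $n$ spanning arcs. The surface $S_1=S\cap M_1$ then
has $n/s=b$ boundary components, and $S_2=S\cap M_2$ has~$s$. By \eqref{eqn:genus},
\[ \chi(S_1)+\chi(S_2)=\chi(S)+n\geq b+s.\]
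So both surfaces consist of discs, and $M_1,M_2$ are solid tori.
\end{proof}

In case (B), Propositions \ref{prop:twist}, \ref{prop:standard} and~\ref{prop:simple}
show that $K=K_{a,b}$. Together with Proposition~\ref{prop:torus}, this proves that the
conditions in Theorem~\ref{thm:main} are necessary. They are sufficient by~\cite{mose71}
and Proposition~\ref{prop:simple}. The assertions about the contact structure
and the rotation number in~(iii) follow from Lemmas \ref{lem:ut} and~\ref{lem:grid}.

\section{Legendrian realisations of the knots of type VII}
\label{section:existence}
The following proposition completes the proof of Theorem~\ref{thm:main}.

\begin{prop}
The mirror image of $K_{a,b}$ has a Legendrian realisation in $(S^3,\xist)$ with
$\tb=1-p$, where $p=a^2+ab+b^2$.
\end{prop}

\begin{proof}
Let $Y=S^3_p(K_{a,b})$, and let $g$ be the genus of~$K_{a,b}$. The genus formula in
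Theorem~\ref{thm:greene} holds for any lens space surgery, so $2g<p$. Write $\xi$
for a universally tight contact structure on~$-Y$.

The dual knot $K^*$ has a grid diagram of size one. This gives a Legendrian realisation
$L^*$ of $K^*$ in $(-Y,\xi)$, see~\cite{bagr09}. The diagram lifts to a grid diagram of
size $p$ in~$S^3$. One of the two Legendrian knots of that diagram is the lift
$\tilde{L}$ of~$L^*$, and their Thurston--Bennequin invariants add up to~$-p$. A Seifert
surface of $K_{a,b}$ lifts, so both knots have genus at most~$g$. The Bennequin
inequality for the second knot gives
\[ \tb(\tilde{L})\geq -p-(2g-1)>1-2p.\]
On the other hand, $\tb(\tilde{L})$ is $p$ times the rational Thurston--Bennequin invariant
of~$L^*$, and the latter is congruent to $1/p$ modulo~$1$. So it is at least $1/p-1$.
After stabilising $L^*$ we may assume equality. The framing $1/p$ is given by
the meridian of~$K_{a,b}$. Hence contact $(+1)$-surgery along $L^*$ produces a contact
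structure $\xi'$ on~$S^3$. By the cancellation lemma \cite[Proposition~6.4.5]{geig08},
the dual Legendrian knot realises the mirror image of $K_{a,b}$ with $\tb=1-p$. It
remains to show that $\xi'$ is tight.

The surgery cobordism with reversed orientation is negative definite, and its map
$\HF(Y)\to\HF(S^3)$ sends the contact class $c(\xi)$ to $c(\xi')$, see~\cite{list04}.
As $\xi$ is Stein fillable, $c(\xi)$ generates the summand of its spin$^c$
structure~$\mathfrak{s}$. By \eqref{eqn:euler}, $c_1(\mathfrak{s})$ is dual to~$\pm\mu$.
Since $p$ is odd, $\mathfrak{s}$ has a unique extension $\mathfrak{t}$ with
$c_1(\mathfrak{t})^2=-1/p$, and all other extensions have smaller square. In the usual
labelling of spin$^c$ structures on a surgery, $\mathfrak{s}$ has the label
$\pm(p-1)/2$. As $(p-1)/2\geq g$, the corresponding torsion coefficient of $K_{a,b}$
vanishes. The surgery formula \cite[Section~7]{ozsz03} therefore gives
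\[ d(Y,\mathfrak{s})=\frac14\Bigl(\frac1p-1\Bigr)=
-\frac14\bigl(c_1(\mathfrak{t})^2+1\bigr).\]
By the criterion \eqref{eqn:degree}, applied to this cobordism, $\mathfrak{t}$ is the only
extension that contributes, and its contribution is non-zero. So $c(\xi')\neq 0$, and
$\xi'=\xist$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Unknots and torus knots give the first two families. In case (iii) of the theorem, a core
of $-Y$ has self-linking $\kappa^2/p$ with $\kappa=b/a$. So $-Y=L(p,q)$ with
$q\equiv\kappa^2\equiv\kappa^{-1}$, and $q^2+q+1\equiv 0\bmod p$. Conversely, suppose that
$q$ satisfies this congruence. Then the ideal $(p,q-\rme^{2\pi\rmi/3})$ in the Eisenstein
integers has norm $p$ and is principal. Hence $p=a^2+ab+b^2$ and
$q\equiv(b/a)^{\pm1}$ for some coprime $1\leq a\leq b$. For $a\geq 2$ we use the theorem.
For $a=1$ we use $T(b,-(b+1))$, which is an unknot if $b=1$; the proof of
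Lemma~\ref{lem:ut} shows that the resulting contact structure is universally tight.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bagr09}
\textsc{K. L. Baker and J. E. Grigsby},
Grid diagrams and Legendrian lens space links,
\textit{J. Symplectic Geom.} \textbf{7} (2009).

\bibitem{berg18}
\textsc{J. Berge},
Some knots with surgeries yielding lens spaces,
arXiv:1802.09722.

\bibitem{boor01}
\textsc{M. Boileau and S. Orevkov},
Quasi-positivit\'e d'une courbe analytique dans une boule pseudo-convexe,
\textit{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{332} (2001).

\bibitem{bona83}
\textsc{F. Bonahon},
Diff\'eotopies des espaces lenticulaires,
\textit{Topology} \textbf{22} (1983).

\bibitem{chli23}
\textsc{A. Christian and Y. Li},
Some applications of Menke's JSJ theorem for symplectic fillings,
\textit{Trans. Amer. Math. Soc.} \textbf{376} (2023).

\bibitem{cgls87}
\textsc{M. Culler, C. McA. Gordon, J. Luecke and P. B. Shalen},
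Dehn surgery on knots,
\textit{Ann. of Math. (2)} \textbf{125} (1987).

\bibitem{dmm12}
\textsc{A. Deruelle, K. Miyazaki and K. Motegi},
Networking Seifert surgeries on knots,
\textit{Mem. Amer. Math. Soc.} \textbf{217} (2012).

\bibitem{dypr13}
\textsc{I. Dynnikov and M. Prasolov},
Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions,
\textit{Trans. Moscow Math. Soc.} \textbf{74} (2013).

\bibitem{elfr09}
\textsc{Ya. Eliashberg and M. Fraser},
Topologically trivial Legendrian knots,
\textit{J. Symplectic Geom.} \textbf{7} (2009).

\bibitem{etgo22}
\textsc{J. B. Etnyre and M. Golla},
Symplectic hats,
\textit{J. Topol.} \textbf{15} (2022).

\bibitem{etho01}
\textsc{J. B. Etnyre and K. Honda},
Knots and contact geometry I: torus knots and the figure eight knot,
\textit{J. Symplectic Geom.} \textbf{1} (2001).

\bibitem{etro21}
\textsc{J. B. Etnyre and A. Roy},
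Symplectic fillings and cobordisms of lens spaces,
\textit{Trans. Amer. Math. Soc.} \textbf{374} (2021);
numbering as in arXiv:2006.16687.

\bibitem{gay02}
\textsc{D. T. Gay},
Symplectic $2$-handles and transverse links,
\textit{Trans. Amer. Math. Soc.} \textbf{354} (2002).

\bibitem{geig08}
\textsc{H. Geiges},
\textit{An Introduction to Contact Topology},
Cambridge University Press (2008).

\bibitem{geon18}
\textsc{H. Geiges and S. Onaran},
Legendrian lens space surgeries,
\textit{Michigan Math. J.} \textbf{67} (2018).

\bibitem{giro00}
\textsc{E. Giroux},
Structures de contact en dimension trois et bifurcations des feuilletages de surfaces,
\textit{Invent. Math.} \textbf{141} (2000).

\bibitem{gost22}
\textsc{M. Golla and L. Starkston},
The symplectic isotopy problem for rational cuspidal curves,
\textit{Compos. Math.} \textbf{158} (2022).

\bibitem{gord81}
\textsc{C. McA. Gordon},
Ribbon concordance of knots in the $3$-sphere,
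\textit{Math. Ann.} \textbf{257} (1981).

\bibitem{gord87}
\textsc{C. McA. Gordon},
On primitive sets of loops in the boundary of a handlebody,
\textit{Topology Appl.} \textbf{27} (1987).

\bibitem{golu89}
\textsc{C. McA. Gordon and J. Luecke},
Knots are determined by their complements,
\textit{J. Amer. Math. Soc.} \textbf{2} (1989).

\bibitem{gree13}
\textsc{J. E. Greene},
The lens space realization problem,
\textit{Ann. of Math. (2)} \textbf{177} (2013).

\bibitem{gree15}
\textsc{J. E. Greene},
L-space surgeries, genus bounds, and the cabling conjecture,
\textit{J. Differential Geom.} \textbf{100} (2015).

\bibitem{grom85}
\textsc{M. Gromov},
Pseudo holomorphic curves in symplectic manifolds,
\textit{Invent. Math.} \textbf{82} (1985).

\bibitem{hedd10}
\textsc{M. Hedden},
Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant,
\textit{J. Knot Theory Ramifications} \textbf{19} (2010).

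\bibitem{hedd11}
\textsc{M. Hedden},
On Floer homology and the Berge conjecture on knots admitting lens space surgeries,
\textit{Trans. Amer. Math. Soc.} \textbf{363} (2011).

\bibitem{hepl13}
\textsc{M. Hedden and O. Plamenevskaya},
Dehn surgery, rational open books and knot Floer homology,
\textit{Algebr. Geom. Topol.} \textbf{13} (2013).

\bibitem{hond00}
\textsc{K. Honda},
On the classification of tight contact structures I,
\textit{Geom. Topol.} \textbf{4} (2000).

\bibitem{khku03}
\textsc{V. M. Kharlamov and Vik. S. Kulikov},
On braid monodromy factorizations,
\textit{Izv. Math.} \textbf{67} (2003).

\bibitem{kmos07}
\textsc{P. Kronheimer, T. Mrowka, P. Ozsv\'ath and Z. Szab\'o},
Monopoles and lens space surgeries,
\textit{Ann. of Math. (2)} \textbf{165} (2007).

\bibitem{levi62}
\textsc{F. Levin},
Solutions of equations over groups,
\textit{Bull. Amer. Math. Soc.} \textbf{68} (1962).

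\bibitem{lisc08}
\textsc{P. Lisca},
On symplectic fillings of lens spaces,
\textit{Trans. Amer. Math. Soc.} \textbf{360} (2008).

\bibitem{list04}
\textsc{P. Lisca and A. I. Stipsicz},
Ozsv\'ath--Szab\'o invariants and tight contact three-manifolds I,
\textit{Geom. Topol.} \textbf{8} (2004).

\bibitem{masa03}
\textsc{D. Matignon and N. Sayari},
Longitudinal slope and Dehn fillings,
\textit{Hiroshima Math. J.} \textbf{33} (2003).

\bibitem{mcdu90}
\textsc{D. McDuff},
The structure of rational and ruled symplectic $4$-manifolds,
\textit{J. Amer. Math. Soc.} \textbf{3} (1990).

\bibitem{mose71}
\textsc{L. Moser},
Elementary surgery along a torus knot,
\textit{Pacific J. Math.} \textbf{38} (1971).

\bibitem{ngth09}
\textsc{L. Ng and D. Thurston},
Grid diagrams, braids, and contact geometry,
arXiv:0812.3665.

\bibitem{ni07}
\textsc{Y. Ni},
Knot Floer homology detects fibred knots,
\textit{Invent. Math.} \textbf{170} (2007).

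\bibitem{niwu14}
\textsc{Y. Ni and Z. Wu},
Heegaard Floer correction terms and rational genus bounds,
\textit{Adv. Math.} \textbf{267} (2014).

\bibitem{ozsz03}
\textsc{P. Ozsv\'ath and Z. Szab\'o},
Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary,
\textit{Adv. Math.} \textbf{173} (2003).

\bibitem{rasm07}
\textsc{J. Rasmussen},
Lens space surgeries and L-space homology spheres,
arXiv:0710.2531.

\bibitem{rara17}
\textsc{J. Rasmussen and S. D. Rasmussen},
Floer simple manifolds and L-space intervals,
\textit{Adv. Math.} \textbf{322} (2017).

\bibitem{scsi26}
\textsc{M. Schmalian and S. Sivek},
Lens space surgeries on knots of small genus,
arXiv:2609.39260.

\bibitem{tovs18}
\textsc{L. Tovstopyat-Nelip},
Grid invariants in universally tight lens spaces,
arXiv:1809.07272.

\end{thebibliography}

\end{document}
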